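\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Bil}{\mathcal{B}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\ff}{\boxtimes}
\newcommand{\pp}{\boxplus}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1}\par\nopagebreak\noindent}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
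\newtheorem{example}[equation]{Example}

\title[A polynomial bound for the Fourier decay exponent]{A polynomial bound for the Fourier decay exponent of multiplicative convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu_1,\ldots,\mu_n$ be compactly supported probability measures on $\R$ with finite $s$-energy. We show that if $n\geq(2/s)^C$, where $C$ is an absolute constant, then
\[
\left|\int e^{-2\pi i\xi x_1\cdots x_n}\,d\mu_1(x_1)\cdots d\mu_n(x_n)\right|\lesssim|\xi|^{-(s/2)^C}.
\]
So the decay exponent in Bourgain's theorem on multiplicative convolutions is polynomial in the dimension. The previous bound, due to Orponen, de Saxc\'e and Shmerkin, was $\exp(-C/s)$. The result follows from an estimate which assumes non-concentration at only one scale, and which has the shape of Vinogradov's bound for exponential sums. The proof uses no sum-product or projection theorem.
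\end{abstract}

\maketitle

\section{Introduction}

Write $\mu_1\ff\cdots\ff\mu_n$ for the law of a product of independent random variables with laws $\mu_1,\ldots,\mu_n$. Bourgain \cite[Theorem 6]{Bo} deduced from the discretised sum-product theorem that this measure has power Fourier decay, provided that the $\mu_j$ are $s$-dimensional and $n$ is large in terms of $s$. His theorem underlies the work of Bourgain and Dyatlov \cite{BD} on spectral gaps for hyperbolic surfaces; see \cite{SS,OR} for other applications and \cite{Li} for a version in $\R^d$.

Orponen, de Saxc\'e and Shmerkin \cite{OdSS} showed that $n>1/s$ factors suffice. Using the Furstenberg set estimate of Ren and Wang \cite{RW}, they also quantified the rate of decay. To state their bound, let $I_s(\mu)=\iint|x-y|^{-s}\,d\mu(x)\,d\mu(y)$, and let $I_s^\delta(\mu)$ be the $s$-energy of $\mu$ mollified by a fixed approximate identity at scale $\delta$.

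\begin{thm}[Exponential bound \cite{OdSS}]\label{old}
There is an absolute constant $C$ with the following property. Let $s\in(0,1]$ and $n\geq C/s$, and let $\epsilon=\epsilon(s)>0$ and $\delta>0$ be small enough. If the probability measures $\mu_1,\ldots,\mu_n$ on $[1,2]$ satisfy $I^\delta_s(\mu_j)\leq\delta^{-\epsilon}$, then
\[
|(\mu_1\ff\cdots\ff\mu_n)^\wedge(\xi)|\leq|\xi|^{-\exp(-C/s)},\qquad\delta^{-1}\leq|\xi|\leq2\delta^{-1}.
\]
\end{thm}

To our knowledge, no better dependence on $s$ appears in the literature, however large $n$ is taken. The exponential comes from the flattening scheme, which goes back to Bourgain, Glibichuk and Konyagin \cite{BGK}. Each round raises the dimension by about $s$ and halves the decay exponent, and about $1/s$ rounds are needed. Sharp incidence estimates do not change this count.

There is a classical parallel. For the sum $\sum_{k\leq N}\exp(2\pi i\xi e^{k/N})$ with $\xi=N^\lambda$, the repeated differencing of Weyl and van der Corput saves a power of $N$ whose exponent is exponentially small in $\lambda$. Vinogradov's method saves $N^{c/\lambda^2}$, see \cite[Chapter 8]{IK}, but it depends on the arithmetic of the integers. Our main result is a bound of Vinogradov's type for arbitrary measures.

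\begin{thm}[Fourier decay under single-scale non-concentration]\label{main}
There is an absolute constant $C_0\geq2$ with the following property. Let
\[
s\in(0,1],\qquad\lambda\geq(2/s)^{C_0},\qquad n\geq\lambda^{C_0},
\]
and $0<\delta\leq\delta_0(s,\lambda,n)$. Suppose that $\mu_1,\ldots,\mu_n$ are Borel probability measures on $[1,2]$ such that
\begin{equation}\label{single}
\mu_j(I)\leq\delta^s\quad\text{for every interval $I$ of length $\delta$.}
\end{equation}
Then
\[
|(\mu_1\ff\cdots\ff\mu_n)^\wedge(\xi)|\leq|\xi|^{-\lambda^{-C_0}},\qquad\delta^{-\lambda}\leq|\xi|\leq\delta^{-2\lambda}.
\]
\end{thm}

An example in \cite{OdSS} shows that \eqref{single} gives no decay at the frequency $\delta^{-1}$ when $s<1/2$. Theorem \ref{main} says that decay returns at higher frequencies. Under energy hypotheses, it yields a polynomial version of Theorem \ref{old}.

\begin{cor}[Polynomial lower bound for the Fourier decay exponent]\label{energy}
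There is an absolute constant $C$ such that the following holds for $s\in(0,1]$, $\tau=(s/2)^C$ and $n\geq1/\tau$.
\begin{enumerate}
\item If $\delta\leq\delta_0(s,n)$ and the probability measures $\mu_1,\ldots,\mu_n$ on $[1,2]$ satisfy $I_s^\delta(\mu_j)\leq\delta^{-\tau}$, then
\[
|(\mu_1\ff\cdots\ff\mu_n)^\wedge(\xi)|\leq|\xi|^{-\tau},\qquad\delta^{-1}\leq|\xi|\leq\delta^{-2}.
\]
\item If $\mu_1,\ldots,\mu_n$ are compactly supported probability measures on $\R$ with $I_s(\mu_j)<\infty$, then $(\mu_1\ff\cdots\ff\mu_n)^\wedge(\xi)=O(|\xi|^{-\tau})$ as $|\xi|\to\infty$.
\end{enumerate}
\end{cor}

\begin{proof}
Put $\lambda=(6/s)^{C_0}$, and choose $C$ so that $4\tau\leq\lambda^{-C_0}$. Then $\lambda\tau\leq s/100$.

For (1), let $r=\delta^{1/\lambda}$. An interval $I$ of length $r$ satisfies $\mu_j(I)^2\lesssim r^sI_s^\delta(\mu_j)\leq r^{s-\lambda\tau}$, so $\mu_j(I)\leq r^{s/3}$. Apply Theorem \ref{main} with $r$ and $s/3$ in place of $\delta$ and $s$.

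For (2), implicit constants may depend on the measures. After rescaling, the supports lie in $[-1,1]$, and $\mu_j(I)\lesssim|I|^{s/2}$ for all intervals. Split each $\mu_j$ according to the intervals $\pm(2^{-k},2^{1-k}]$, $k\geq1$. A product of pieces with indices $k_1,\ldots,k_n$ has mass $p\lesssim2^{-(s/2)\sum k_j}$. Hence $\sum p^{1/2}<\infty$, and the products with $p\leq|\xi|^{-2\tau}$ contribute $O(|\xi|^{-\tau})$ in total.

In any other product, normalise the pieces and dilate them to $[1,2]$. The new frequency $\xi'=\pm2^{-\sum k_j}\xi$ has $|\xi'|\geq|\xi|^{1/2}$ when $|\xi|$ is large. Intervals of length $r=|\xi'|^{-1/\lambda}$ now have mass $\lesssim|\xi|^{2\tau}r^{s/2}\leq r^{s/2-4\lambda\tau}$, hence at most $r^{s/3}$. By Theorem \ref{main}, this product contributes at most $p|\xi'|^{-4\tau}\leq p|\xi|^{-\tau}$.
\end{proof}

With Frostman's lemma, we obtain a real counterpart of the estimate of \cite{BGK} for exponential sums over small multiplicative subgroups, with a polynomial exponent.

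\begin{cor}\label{sets}
If $n\geq(2/s)^C$ and the Borel sets $A_1,\ldots,A_n\subset\R$ have Hausdorff dimension greater than $s$, then $A_1\cdots A_n$ has Fourier dimension at least $(s/2)^C$. In particular, a Borel subgroup of $\R^\times$ of Hausdorff dimension $s$ has Fourier dimension at least $(s/2)^C$.
\end{cor}

All three polynomial relations in Theorem \ref{main} are best possible, apart from the value of $C_0$.

\begin{example}
Fix $s<1$ and $\lambda\geq1$. For a large integer $M$, put $\delta=1/(2M)$, $l=\lfloor\lambda\rfloor+1$ and $\xi=M^l$. The uniform measure on $\{1+a/M:a\in\Z,\ 0\leq a\leq\delta^{-s}\}$ satisfies \eqref{single}. Expand the phase $M^l\prod_{j\leq n}(1+a_j/M)$. It is an integer if $n\leq l$, and it is within $O_n(M^{(l+1)s-1})$ of an integer if $(l+1)s<1$. So there is no decay unless $n>\lambda$ and $\lambda\geq1/s-2$.

Next, let $\mu$ be uniform on $\{e^{2k\delta}:k\in\Z\}\cap[1,2]$. Then $\mu^{\ff n}$ is carried by a $\delta$-separated set of $O(n/\delta)$ points. The mean square of its Fourier transform on $[\delta^{-\lambda},\delta^{-2\lambda}]$ is therefore $\gtrsim\delta/n$. So for no $n$ can the exponent in Theorem \ref{main} exceed $1/(2\lambda)$. Likewise, the exponent in Corollary \ref{energy}(2) cannot exceed $s/2$, because $\R^\times$ has Borel subgroups of every dimension in $(0,1)$ \cite{EV}.
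\end{example}

\begin{remark}
The constant $C_0$ is effective, but large. Corollary \ref{energy} uses more factors than Theorem \ref{old}, and says nothing about the range $n\sim1/s$. We do not determine the least number of factors for which the exponent is polynomial.
\end{remark}

\subsection*{Notation}
The letters $c,C$ stand for positive absolute constants, which may change from line to line. Other dependencies in $\lesssim$ and $O(\cdot)$ are shown by subscripts. We put $\chi(x)=e^{-2\pi ix}$ and, throughout, $q=2/3$. Additive convolution powers are written $\mu^{\pp k}$, and $kT$ is the $k$-fold sumset of $T$, with $0T=\{0\}$. The symbol $\E_{x\in X}$ is the average over a finite set $X$. The \emph{length} of a polynomial is the sum of the absolute values of its coefficients. For finite sets $X,Y\subset\R$ and $\zeta\in\R$, let
\[
\Bil(\zeta;X,Y)=\sup\bigl|\E_{x\in X}\E_{y\in Y}f(x)g(y)\chi(\zeta xy)\bigr|,
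\]
where the supremum is over $f,g$ with $\E_{X}|f|^2\leq1$ and $\E_Y|g|^2\leq1$.

\subsection*{Sketch of proof of Theorem \ref{main}}
Suppose that the Fourier transform is large at $\xi$. We may replace $\mu_1$ and $\mu_2$ by uniform measures on finite binary Cantor sets $X$ and $Y$. If many branching scales of $X$ are dual to branching scales of $Y$ at a frequency $\zeta$, then $\Bil(\zeta;X,Y)$ is small (Section \ref{sec:trees}). There is no such duality at $\xi$, so we move the frequency.

The other factors let us replace $\xi$ by roughly $\xi P(g)$. Here $g$ is close to $1$, and $P$ is any integer polynomial with $P(1)=0$. The essential point, proved in Section \ref{sec:diff}, is that the cost in the exponent is polynomial in the degree and the length of $P$. Ordinary differencing corresponds to $P=(z-1)^j$, which has length $2^j$. But there are polynomials of degree and length $j^{O(1)}$ with a zero of the same order at $1$ (Section \ref{sec:poly}). With a product of two of these, we can move $\xi$ to a frequency where the scales of $X$ and $Y$ match, and this is a contradiction (Section \ref{sec:proof}).

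The difficulty in Section \ref{sec:diff} is that a large Fourier coefficient gives information about only a tiny proportion of sums and products, while $P(g)$ is one particular sum of products. So we first need sets that are almost invariant in the strong sense that a whole sumset $U+A$ is not much larger than $U$. Section \ref{sec:invariant} constructs them at polynomial cost. Apart from basic Fourier analysis, the only result we quote without proof is Pl\"unnecke's inequality.

\section{The bilinear case}\label{sec:trees}

We begin with the Cantor sets on which the cancellation will be found.

\begin{definition}
Let $S\subset\Z$ be finite. An \emph{$S$-tree} is a set $\{x_\omega:\omega\in\{0,1\}^S\}\subset\R$ such that
\[
q^a/3\leq|x_\omega-x_{\omega'}|\leq q^a
\]
whenever $\omega\neq\omega'$ and $a$ is the least element of $S$ with $\omega_a\neq\omega'_a$.
\end{definition}

If $S'\subset S$, then fixing the coordinates outside $S'$ partitions an $S$-tree into $S'$-trees. Non-concentration at one scale already produces large trees. The count of level sets used to prove this is adapted from Pach, Solymosi and Tardos \cite{PST}.

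\begin{lemma}[Existence of trees]\label{trees}
Let $s>0$ be smaller than a suitable absolute constant, and let $L\geq1$ be an integer. Let $\mu$ be a finite Borel measure, and let $E$ be a Borel subset of a unit interval with $\mu(E)>0$. Assume that $\mu(I)\leq q^{sL/2}\mu(E)$ for all intervals $I$ of length $q^L$. Then $E$ contains an $S$-tree with $S\subset\{0,\ldots,L-1\}$ and $|S|\geq s^2L$.
\end{lemma}

\begin{proof}
Put $p=q^{sL/2}\mu(E)$ and $\kappa=s/10$, and define $\gamma$ by $2\kappa^\gamma=1$. For a Borel set $F$ contained in an interval of length $q^a$, $0\leq a\leq L$, let $\mathcal S_a(F)$ be the family of sets $S\subset\{a,\ldots,L-1\}$ such that $F$ contains an $S$-tree. We claim that
\begin{equation}\label{signatures}
|\mathcal S_a(F)|\geq\bigl((1-\kappa)^{L-a}\mu(F)/p\bigr)^\gamma.
\end{equation}
For $a=L$ this holds because $\mu(F)\leq p$, and a point is a $\emptyset$-tree. Let $a<L$, and assume the claim for $a+1$. Let $F_0,F_1$ be the parts of $F$ in the left and right thirds of the interval. If $\mu(F_i)<\kappa\mu(F)$ for some $i$, apply the claim to $F\setminus F_i$, which lies in an interval of length $q^{a+1}$. Otherwise, observe that $\mathcal S_a(F)$ contains both families $\mathcal S_{a+1}(F_i)$. It also contains $S\cup\{a\}$ for every $S$ in their intersection. Hence
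\[
|\mathcal S_a(F)|\geq|\mathcal S_{a+1}(F_0)|+|\mathcal S_{a+1}(F_1)|,
\]
and \eqref{signatures} follows from $2\kappa^\gamma=1$.

In particular, $|\mathcal S_0(E)|\geq\exp(\gamma sL/20)$. At most $(e/s^2)^{s^2L}$ subsets of $\{0,\ldots,L-1\}$ have fewer than $s^2L$ elements. Since $\gamma\sim1/\log(1/s)$, this number is smaller when $s$ is small.
\end{proof}

The next estimate is a form of the fractal uncertainty principle. Its proof gains a constant at each scale, as in the version of Dolgopyat's method due to Dyatlov and Jin \cite{DJ}.

\begin{proposition}[Bilinear estimate]\label{bilinear}
Let $X$ be an $S_1$-tree and $Y$ an $S_2$-tree. If $m\in\Z$ and $10^{-3}\leq|\zeta|q^m\leq1/2$, then
\[
\Bil(\zeta;X,Y)\leq\exp\bigl(-c\,|S_1\cap(m-S_2)|\bigr).
\]
\end{proposition}

\begin{proof}
The matrix
\begin{equation}\label{matrix}
\frac12\begin{pmatrix}1&1\\ \chi(\alpha_0)&\chi(\alpha_1)\end{pmatrix}
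\end{equation}
has norm $\bigl((1+|\cos\pi(\alpha_0-\alpha_1)|)/2\bigr)^{1/2}$. For $10^{-4}\leq|\alpha_0-\alpha_1|\leq1/2$, this is at most an absolute constant $\beta<1$. Fix an integer $G\geq1$ with $\exp(2\pi q^G)\leq\beta^{-1/2}$.

Choose a $G$-separated set $S\subset S_1\cap(m-S_2)$ with $|S|\geq|S_1\cap(m-S_2)|/G$. Partition $X$ into $S$-trees and $Y$ into $(m-S)$-trees. By Cauchy--Schwarz, $\Bil(\zeta;X,Y)$ is at most the maximum of the same quantity over pairs of pieces. So it is enough to show that $\Bil(\zeta;X,Y)\leq\beta^{k/2}$ when $S_1=S$, $S_2=m-S$ and $|S|=k$. We use induction on $k$. The case $k=0$ is trivial.

Let $a=\min S$. Split $X=X_0\cup X_1$ according to the coordinate $a$, and pick $x_i\in X_i$. The finest level of $Y$ is $m-a$. So $Y$ is a union of pairs $\{p,p+\Delta_p\}$, where $p$ runs over a tree $Y_0$ with this level removed, and $q^{m-a}/3\leq|\Delta_p|\leq q^{m-a}$. For $x\in X_i$ and $y=p+\Delta$ with $\Delta\in\{0,\Delta_p\}$, write
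\begin{equation}\label{factor}
\chi(\zeta xy)=\chi(\zeta xp)\,\chi(\zeta x_i\Delta)\cdot\chi(\zeta(x-x_i)\Delta).
\end{equation}
Without its last factor, this kernel sends a function $f$ on $X$ to
\[
p+\Delta\longmapsto\frac12\sum_{i=0,1}\chi(\zeta x_i\Delta)F_i(p),\qquad F_i(p)=\E_{x\in X_i}f(x)\chi(\zeta xp).
\]
For each $p$, the vector $(F_0(p),F_1(p))$ is multiplied by \eqref{matrix} with $\alpha_i=\zeta x_i\Delta_p$, and $10^{-4}\leq|\alpha_0-\alpha_1|\leq1/2$. By the induction hypothesis for $(X_i,Y_0)$, this operator has norm at most $\beta\cdot\beta^{(k-1)/2}$.

In the last factor of \eqref{factor}, $\zeta(x-x_i)\Delta$ is a function of $x$ times a function of $y$, and the product of their sup norms is at most $q^G$. Expanding the exponential in a power series shows that this factor multiplies the norm by at most $\exp(2\pi q^G)\leq\beta^{-1/2}$.
\end{proof}

\section{Almost invariant sets for additive convolutions}\label{sec:invariant}

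The lemma below says that a few summands of a long random sum can be set to \emph{arbitrary} values in large sets, without making a given event much less likely. It is related to the asymmetric Balog--Szemer\'edi--Gowers theorem \cite[\S2.6]{TV} and to its many-summand form due to Borenstein and Croot \cite{BC}. The proofs of those results proceed by repeated doubling or halving, at an exponential cost which we cannot afford. We use instead a single application of dependent random choice \cite{Go,FS}. For an integer $w\geq2$, put
\[
m(w)=72w^5.
\]

\begin{lemma}\label{invariant}
Let $w\geq2$, $m=m(w)$ and $N\geq N_0(w)$. Let $W_1,\ldots,W_m$ be independent real random variables with law $\mu$, where $|\spt\mu^{\pp m}|\leq N$. Let $\Psi\colon\R\to[0,1]$ satisfy
\[
\alpha:=\E\Psi(W_1+\cdots+W_m)\geq1/N.
\]
Then there are non-empty sets $A\subset\spt\mu$ and $U\subset\spt\mu^{\pp(w-1)}$ such that
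\[
\mu(A)\geq N^{-1/w},\qquad|U+A|\leq N^{1/w}|U|,
\]
and, with $Z=W_{w+1}+\cdots+W_m$,
\begin{equation}\label{everyx}
\E\Psi(x+Z)\geq N^{-1/w}\alpha\qquad\text{for all }x\in U+A.
\end{equation}
If $\Psi=\mathbf 1_\Omega$, there is also a non-empty $V\subset\Omega\cap\spt\mu^{\pp m}$ with $|V+A|\leq\alpha^{-1}N^{2/w}|V|$.
\end{lemma}

\begin{proof}
Divide the summands into $w$ blocks of size $k=72w^4$. Let $f$ and $g$ be the mass functions of $\mu^{\pp k}$ and $\mu^{\pp(k-1)}$. When $f(v)>0$, set
\[
E_v=\{a\in\spt\mu:g(v-a)\geq f(v)/2\}.
\]
Then $\sum_{a\notin E_v}\mu(a)g(v-a)\leq f(v)/2$. So, conditionally on $W_1+\cdots+W_k=v$, each of these $k$ summands lies in $E_v$ with probability at least $1/2$. Consequently, with conditional probability at least $1/4$, at least $k/4$ of them do. Without conditioning, the last event has probability at most $2^k\mu(E_v)^{k/4}$. Thus $f(v)/4\leq2^k\mu(E_v)^{k/4}$, which gives
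\begin{equation}\label{Ev}
\mu(E_v)\geq2^{-5}f(v)^{4/k}.
\end{equation}

Let $\bv=(v_1,\ldots,v_w)$ be random with mass function $\alpha^{-1}\Psi(\sum v_i)\prod f(v_i)$. Put $E(\bv)=E_{v_1}\times\cdots\times E_{v_w}$ and $p(\ba)=\Pb(\ba\in E(\bv))$. For every $\ba=(a_1,\ldots,a_w)$,
\begin{equation}\label{pa}
\E\Psi\Bigl(\sum a_i+Z\Bigr)=\sum_{v_1,\ldots,v_w}\Psi\Bigl(\sum v_i\Bigr)\prod g(v_i-a_i)\geq2^{-w}\alpha\,p(\ba).
\end{equation}
We therefore look for a large product set on which $p$ is nowhere small.

Since $\bv$ takes at most $N^w$ values and $\alpha\geq1/N$, we have $\prod f(v_i)\geq N^{-w-2}$ with probability at least $1/2$. By \eqref{Ev}, for large $N$,
\[
\int p\,d\mu^{\otimes w}=\E\,\mu^{\otimes w}(E(\bv))\geq2^{-5w-1}N^{-4(w+2)/k}\geq N^{-9w/k}.
\]
Let $\mathbf A$ be the intersection of $t=4w^2$ independent copies of $E(\bv)$. This is a product set $A_1\times\cdots\times A_w$. By Jensen's inequality,
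\[
\E\,\mu^{\otimes w}(\mathbf A)=\int p^t\,d\mu^{\otimes w}\geq N^{-9wt/k}=N^{-1/(2w)}.
\]
The probability that $\mathbf A$ contains some $\ba$ with $p(\ba)<N^{-1/(2w)}$ is at most $N^wN^{-t/(2w)}=N^{-w}$. So we can fix an outcome in which $\mathbf A$ contains no such point and
\[
\prod\mu(A_i)\geq N^{-1/(2w)}-N^{-w}\geq N^{-1/w}.
\]
By \eqref{pa}, the inequality in \eqref{everyx} holds for all $x\in A_1+\cdots+A_w$.

As $|A_1+\cdots+A_w|\leq N$, there is $0\leq i<w$ with $|A_1+\cdots+A_{i+1}|\leq N^{1/w}|A_1+\cdots+A_i|$, the empty sum being $\{0\}$. Pick $a_j\in A_j$ for $j\geq i+2$, and take
\[
A=A_{i+1},\qquad U=A_1+\cdots+A_i+a_{i+2}+\cdots+a_w.
\]
Finally, let $\Psi=\mathbf 1_\Omega$ and fix $a\in A$. By \eqref{everyx}, for some value $z$ of $Z$ the set $V=(U+a+z)\cap\Omega$ has at least $N^{-1/w}\alpha|U|$ elements. It remains to note that $|V+A|\leq|U+A|$.
\end{proof}

We apply this to the set where a Fourier transform is large. Let $\Phi=\widehat\sigma$ for a probability measure $\sigma$, and let $W_1,W_2,\ldots$ be independent copies of a random variable $W$. For even $l\geq2$,
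\begin{equation}\label{holder}
\E\Bigl|\Phi\Bigl(\sum_{k=1}^l(-1)^kW_k\Bigr)\Bigr|\geq\bigl(\E|\Phi(W)|\bigr)^l.
\end{equation}
To see this, write $|\Phi|=\omega\Phi$ with $|\omega|=1$. By H\"older's inequality, the right side is at most $\int|\E\,\omega(W)\chi(Wy)|^l\,d\sigma(y)$. Now expand the power.

\begin{lemma}[Almost invariant sets of large Fourier coefficients]\label{spectrum}
Let $w\geq2$, $m=m(w)$, $0<\gamma\leq1/(mw)$, $M\geq1$ and $R\geq R_0(w,M)$. Let $\Phi$ be the Fourier transform of a probability measure. Let $W$ take values in $R^{-2}\Z\cap[-M,M]$, and assume that $\E|\Phi(W)|\geq R^{-\gamma}$. Then there are non-empty finite sets $A\subset\R$ and $U\subset[-mM,mM]$ with
\[
\Pb(W\in A)\geq R^{-3/w},\qquad|U+A|\leq R^{8/w}|U|,\qquad|\Phi|\geq\tfrac12R^{-m\gamma}\ \text{ on }U.
\]
\end{lemma}

\begin{proof}
Let $\Omega=\{|\Phi|\geq\frac12R^{-m\gamma}\}$. By \eqref{holder}, $\sum_{k\leq m}(-1)^kW_k\in\Omega$ with probability at least $\frac12R^{-m\gamma}$. Let $\mu$ be the average of the laws of $W$ and $-W$. Then $\mu^{\pp m}(\Omega)\geq2^{-m-1}R^{-m\gamma}\geq R^{-2/w}$. The last part of Lemma \ref{invariant}, with $N=R^3$, gives sets $A$ and $U\subset\Omega$ with $\mu(A)\geq R^{-3/w}$ and $|U+A|\leq R^{8/w}|U|$. Since $\Omega=-\Omega$, one of the pairs $(A,U)$ and $(-A,-U)$ is as required.
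\end{proof}

\section{The differencing step}\label{sec:diff}

We now show that a large Fourier coefficient can be moved to other frequencies at polynomial cost. Call $P\in\Z[z_1,z_2]$ \emph{$d$-admissible} if $P(1,1)=0$, and if its length and its degree in each variable are at most $d$. For finite non-empty sets $X,Y\subset[1,2]$, write
\begin{equation}\label{Psi}
\Psi_\xi(t)=\E_{y\in Y}\bigl|\E_{x\in X}\chi(\xi e^txy)\bigr|^2.
\end{equation}

\begin{proposition}[Differencing by a polynomial]\label{diff}
For every integer $d\geq2$ there is an integer $n_0$, with $d\leq n_0\leq d^C$, such that the following holds when $R:=|\xi|$ is large enough in terms of $d$. Let $X,Y\subset[1,2]$ be finite and non-empty, and let $\nu$ be a probability measure on $R^{-2}\Z\cap[0,1/n_0]$ with
\[
\int\Psi_\xi\,d\nu^{\pp n_0}\geq R^{-1/n_0}.
\]
Then there is a set $T\subset\spt\nu$ with $\nu(T)\geq R^{-1/d}$ and the following property. For every $\mathbf T\subset T\times T$ with $|\mathbf T|\geq R^{1/d}$, there are distinct $\bt,\bt'\in\mathbf T$ and $\theta\in[1,3]$ such that
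\[
\Bil\bigl(\xi\theta P(e^{t_1-t_1'},e^{t_2-t_2'});X,Y\bigr)\geq R^{-1/d}
\]
for every $d$-admissible polynomial $P$.
\end{proposition}

We use Pl\"unnecke's inequality in the following form \cite{Pe}. If $H_0,T$ are finite non-empty sets with $|H_0+T|\leq K|H_0|$, then some non-empty $H\subset H_0$ satisfies $|H+jT|\leq K^j|H|$ for all $j\geq0$.

\begin{proof}[Proof of Proposition \ref{diff}]
Set
\[
w=400d^3,\qquad m=m(w),\qquad w_0=10m^2w,\qquad n_0=m(w_0)^2,\qquad K=R^{8/w}.
\]
Thus $K^{50d^2}=R^{1/d}$. Let $[v]$ be the largest element of $R^{-2}\Z$ not exceeding $v$.

\step{Step 1: Multiplicative structure}
Apply Lemma \ref{invariant}, with parameters $w_0$ and $N=R^3$, to the law $\nu^{\pp m(w_0)}$ and the function $\Psi_\xi$. Call the resulting sets $A_0$ and $U_0$. Since $\nu^{\pp m(w_0)}(A_0)\geq R^{-3/w_0}$, we can apply the lemma again, now to $\nu$ and $\mathbf 1_{A_0}$. This gives a set $T$ with $\nu(T)\geq R^{-3/w_0}\geq R^{-1/d}$, and a non-empty $H_0\subset A_0$ with $|H_0+T|\leq R^{9/w_0}|H_0|$. By Pl\"unnecke's inequality, there is a non-empty $H\subset A_0$ with
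\begin{equation}\label{HT}
|H+jT|\leq K|H|,\qquad0\leq j\leq2d.
\end{equation}
Return to the first application. Average \eqref{everyx} over the points $h+u$ with $(h,u)\in H\times U_0$, fix a suitable value $z$ of $Z$, and put $H'=U_0+z$. Then
\begin{equation}\label{HH}
|H+H'|\leq K|H'|,\qquad\E_{h\in H}\E_{h'\in H'}\Psi_\xi(h+h')\geq R^{-4/w_0}.
\end{equation}
The sets $H$, $H'$ and $H+H'$ lie in $[0,1]$.

\step{Step 2: Two layers of additive structure}
Define
\[
\Phi_2(v)=\E_{y\in Y}\chi(\xi vy),\qquad\Phi_1(v)=\E_{h'\in H'}\Phi_2(e^{h'}v).
\]
Both are Fourier transforms of probability measures, and both are $O(R)$-Lipschitz. The average in \eqref{HH} equals $\E_{h\in H}\E_{x,x'\in X}\Phi_1(e^h(x-x'))$. So for some $x_0\in X$, the set $B=X-x_0$ satisfies
\[
\E_{h\in H}\E_{b\in B}|\Phi_1([e^hb])|\geq R^{-4/w_0}-O(R^{-1})\geq R^{-1/(2m^2w)}.
\]
Lemma \ref{spectrum} provides sets $A_1$ and $U\subset[-3m,3m]$ with
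\begin{equation}\label{layer1}
\Pb_{h\in H,\,b\in B}\bigl([e^hb]\in A_1\bigr)\geq R^{-3/w},\qquad|U+A_1|\leq K|U|,
\end{equation}
and $|\Phi_1|\geq\frac12R^{-1/(2mw)}$ on $U$. The last property implies that
\[
\E_{h'\in H'}\E_{u\in U}|\Phi_2([e^{h'}u])|\geq R^{-1/(mw)}.
\]
A second use of Lemma \ref{spectrum} gives sets $A_2$ and $V$ with
\begin{equation}\label{layer2}
\Pb_{h'\in H',\,u\in U}\bigl([e^{h'}u]\in A_2\bigr)\geq R^{-3/w},\qquad|V+A_2|\leq K|V|,
\end{equation}
and $|\Phi_2|\geq1/K$ on $V$. Put
\begin{gather*}
H_b=\{h\in H:[e^hb]\in A_1\},\qquad U_{h'}=\{u\in U:[e^{h'}u]\in A_2\},\\
H''=\{h'\in H':|U_{h'}|\geq|U|/K\}.
\end{gather*}
Since $R^{-3/w}\geq2/K$, we have $\E_b|H_b|\geq|H|/K$ and $|H''|\geq|H'|/K$.

\step{Step 3: A progression in $H_b+H''$}
Sets as sparse as $H_b$ need not contain arithmetic progressions, but sums of two such sets do. This is the reason for having two layers. The argument is a variant of one of Croot, Ruzsa and Schoen \cite{CRS}.

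The sum of $|H_b\cap(\eta-H'')|$ over $\eta\in H+H'$ is $|H_b||H''|$. By \eqref{HH}, we can therefore fix $\eta\in[0,1]$ so that the sets $G_b=H_b\cap(\eta-H'')$ satisfy
\[
\E_b|G_b|\geq K^{-3}|H|.
\]
Let $\theta=e^\eta$, $\mathcal I=\{0,\ldots,d\}^2$ and $\ell=|\mathcal I|\leq4d^2$. For $\bi=(i_1,i_2)\in\mathcal I$, choose $g_\bi\in H+(i_1+i_2)T$ uniformly and independently. For $b\in B$ and $\bt\in\mathbf T$, consider the event
\[
\mathcal E(b,\bt):\qquad g_\bi-\bi\cdot\bt\in G_b\quad\text{for all }\bi\in\mathcal I.
\]
Since $G_b+\bi\cdot\bt\subset H+(i_1+i_2)T$, \eqref{HT} shows that its probability is at least $(|G_b|/(K|H|))^\ell$.

Now let $b\in B$ and $\bt,\bt'\in\mathbf T$ also be uniform and independent. By Jensen's inequality, $\mathcal E(b,\bt)$ has probability at least $K^{-4\ell}$. By Cauchy--Schwarz, $\mathcal E(b,\bt)\cap\mathcal E(b,\bt')$ has probability at least $K^{-8\ell}$. On the other hand, $\Pb(\bt=\bt')\leq K^{-50d^2}\leq\frac12K^{-8\ell}$. So we can fix the $g_\bi$ and $\bt\neq\bt'$ in such a way that both events hold for all $b$ in a set $B_1\subset B$ with $|B_1|\geq\frac12K^{-8\ell}|B|$. Define
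\[
h_\bi=g_\bi-\bi\cdot\bt',\qquad h_\bi'=\eta-(g_\bi-\bi\cdot\bt).
\]
For all $\bi\in\mathcal I$ and $b\in B_1$, we then have
\begin{equation}\label{progression}
h_\bi\in H_b,\qquad h'_\bi\in H'',\qquad h_\bi+h'_\bi=\eta+\bi\cdot(\bt-\bt').
\end{equation}

\step{Step 4: Affine copies of one set inside $A_2$}
Choose $r_\bi\in U+A_1$ uniformly and independently. Let $b\in B_1$. Since $[e^{h_\bi}b]\in A_1$, the set $U_{h'_\bi}+[e^{h_\bi}b]$ is contained in $U+A_1$. By \eqref{layer1} and the definition of $H''$, it contains $r_\bi$ with probability at least $K^{-2}$. So we can fix the $r_\bi$ and a set $B_2\subset B_1$, with $|B_2|\geq\frac12K^{-10\ell}|B|$, such that
\[
a_\bi(b):=\bigl[e^{h'_\bi}\bigl(r_\bi-[e^{h_\bi}b]\bigr)\bigr]\in A_2\qquad\text{for all }\bi\in\mathcal I,\ b\in B_2.
\]
By \eqref{progression},
\begin{equation}\label{affine}
a_\bi(b)=e^{h'_\bi}r_\bi-\theta e^{\bi\cdot(\bt-\bt')}b+O(R^{-2}).
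\end{equation}

\step{Step 5: Summing the copies}
Let $P$ be $d$-admissible. We may assume that $P\neq0$. As $P(1,1)=0$, its length $l\leq d$ is even, and $P(\mathbf z)=\sum_{k=1}^l(-1)^k\mathbf z^{\bi_k}$ for some $\bi_1,\ldots,\bi_l\in\mathcal I$, with repetitions allowed. By \eqref{holder},
\[
\E_{v_1,\ldots,v_l\in V}\Bigl|\Phi_2\Bigl(\sum_k(-1)^kv_k\Bigr)\Bigr|\geq K^{-l}.
\]
For $b\in B_2$, substitute $p_k=v_k+a_{\bi_k}(b)$, and enlarge the range of each $p_k$ to all of $V+A_2$. By \eqref{layer2},
\[
\E_{p_1,\ldots,p_l\in V+A_2}\Bigl|\Phi_2\Bigl(\sum_k(-1)^k\bigl(p_k-a_{\bi_k}(b)\bigr)\Bigr)\Bigr|\geq K^{-2d}.
\]
The range of the $p_k$ no longer depends on $b$. Sum over $b\in B_2$, fix the best $p_1,\ldots,p_l$, and insert \eqref{affine}. With $\beta=\theta P(e^{t_1-t_1'},e^{t_2-t_2'})$, we find a real number $v_0$ such that
\[
\E_{b\in B}|\Phi_2(v_0+\beta b)|\geq\tfrac12K^{-10\ell-2d}-O(dR^{-1})\geq K^{-50d^2}=R^{-1/d}.
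\]
The left side equals $\E_{x\in X}|\E_{y\in Y}g(y)\chi(\xi\beta xy)|$, where $g(y)=\chi(\xi(v_0-\beta x_0)y)$. It is therefore at most $\Bil(\xi\beta;X,Y)$.
\end{proof}

\section{Short polynomials with a zero of prescribed order}\label{sec:poly}

Finding a short integer polynomial with a zero of high order at $1$ is the Prouhet--Tarry--Escott problem. When the order is prescribed exactly, polynomial bounds on the length are due to Hua \cite{Hua}; see also Wooley \cite{Wo}. We need to bound the degree as well, so we give a proof. The rounding procedure in it is borrowed from sigma-delta quantisation, see \cite{DD}.

\begin{lemma}\label{tarry}
For every integer $k\geq1$ there is $P_k\in\Z[z]$, of degree and length $O(k^{100})$, which vanishes at $1$ to order exactly $k$.
\end{lemma}

\begin{proof}
For bounded $k$ take $(z-1)^k$, so assume that $k$ is large. Put $b=k^3$, $M=k^{40}$ and $\ell=kM+1$. For a real polynomial $Q$, let $c_i(Q)=Q^{(i)}(1)/i!$ and $\pi(Q)=(c_0(Q),\ldots,c_k(Q))$. If $Q$ has degree less than $D$ and coefficients bounded by $h$, then $|c_i(Q)|\leq hD^{i+1}$.

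On the $2^b$ polynomials of degree less than $b$ with coefficients in $\{0,1\}$, the map $\pi$ takes $\exp(O(k^2\log k))$ values. Two of them thus have the same image. Their difference, up to sign, is a monic polynomial $F$ of degree less than $b$ and length at most $b$, divisible by $(z-1)^{k+1}$.

Let $\mathcal P$ be the set of integer polynomials of degree less than $\ell$ with coefficients bounded by $2b$. We claim that for every real $Q$ of degree less than $\ell$, with coefficients bounded by $1$, there is $P\in\mathcal P$ with
\begin{equation}\label{rounding}
|c_i(P)-c_i(Q)|\leq b^{i+1},\qquad0\leq i\leq k.
\end{equation}
Indeed, for $j=\ell-1-\deg F,\ldots,0$ in decreasing order, subtract $\theta_jz^jF$, choosing $\theta_j\in[0,1)$ so that the coefficient of $z^{j+\deg F}$ becomes an integer. This preserves $\pi(Q)$ and changes each coefficient by at most $b$ in total. Then round the lowest $\deg F$ coefficients to integers. This proves the claim.

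The claim applies to $Q=\sum_{i=0}^k\beta_i(z^M-1)^i$ whenever $0\leq\beta_i\leq4^{-i-1}$. The linear map $(\beta_i)\mapsto\pi(Q)$ is triangular with diagonal entries $M^i$, so these $\pi(Q)$ fill a set of volume $\prod_iM^i4^{-i-1}$. By \eqref{rounding},
\begin{equation}\label{lower}
|\pi(\mathcal P)|\geq\prod_{i=0}^kM^i(8b)^{-i-1}.
\end{equation}

Let $\mathcal J$ be the set of $i\in\{0,\ldots,k\}$ such that some element of $\mathcal P-\mathcal P$ vanishes at $1$ to order exactly $i$. The first coordinate in which two points of $\pi(\mathcal P)$ differ belongs to $\mathcal J$. So a point of $\pi(\mathcal P)$ is determined by its coordinates in $\mathcal J$, and
\[
|\pi(\mathcal P)|\leq\prod_{i\in\mathcal J}(4b\ell^{i+1}+1)\leq\prod_{i\in\mathcal J}(10bkM)^{i+1}.
\]
Write $\Sigma=\sum_{0\leq i\leq k,\,i\notin\mathcal J}(i+1)$. Comparison with \eqref{lower} gives
\[
M^{\Sigma-k-1}\leq(80k^7)^{(k+1)(k+2)/2}\leq k^{4k^2}=M^{k^2/10}.
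\]
If $\mathcal J$ missed at least half of $\{0,\ldots,k\}$, we would have $\Sigma\geq k^2/8$, which is impossible for large $k$. Hence $\mathcal J$ meets $k-\mathcal J$. So a product of two elements of $\mathcal P-\mathcal P$ vanishes at $1$ to order exactly $k$. Its degree is at most $2\ell$, and its length is at most $(4b\ell)^2$.
\end{proof}

Proposition \ref{bilinear} requires the frequency to be known up to an absolute factor. We obtain this precision by replacing $z$ with a power of $z$.

\begin{cor}\label{tuning}
For every integer $J\geq2$ there are positive integers $d_1,M\leq J^C$ and a number $t_0>0$ with the following property. If $j\in\{1,\ldots,J\}$, $0<|t|\leq t_0$ and $M|t|\leq r\leq5M|t|$, then there is $P\in\Z[z]$, of degree and length at most $d_1$, such that $P(1)=0$ and
\[
\tfrac12r^j\leq|P(e^t)|\leq3r^j.
\]
\end{cor}

\begin{proof}
Let $b\leq J^C$ be an integer bounding the degrees and lengths of $P_1,\ldots,P_J$. As $t\to0$, we have $P_j(e^t)=(1+O_J(|t|))a_jt^j$, where $a_j=c_j(P_j)$ is an integer with $1\leq|a_j|\leq b^{2j}$. Put $M=Jb^2$ and $d_1=5Mb$. The number $\kappa=r/(|t||a_j|^{1/j})$ lies in $[J,5M]$, so $k=\lceil\kappa\rceil$ satisfies $1\leq(k/\kappa)^j\leq e$. Take $P(z)=P_j(z^k)$.
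\end{proof}

\section{A polynomial lower bound for the exponent}\label{sec:proof}

On a logarithmic scale, Proposition \ref{diff} and Corollary \ref{tuning} move a frequency $D$ to $D-ju-j'u'$. Here $u$ and $u'$ are, up to a fixed shift, branching levels of a third tree. We first show that for most $(u,u')$, some choice of $j$ and $j'$ matches the scales in Proposition \ref{bilinear}.

\subsection{Matching the scales}

\begin{lemma}\label{matching}
Let $\rho\in(0,1)$, $D\in\R$ and $J_0=\lceil\rho^{-7}\rceil$. Let $S_1,S_2\subset\{0,\ldots,L-1\}$ have at least $\rho L$ elements each. Call $(u,u')\in(0,L]^2$ \emph{good} if there are integers $j,j',m$ with
\[
1\leq j'\leq J_0,\qquad0\leq D-ju-j'u'-m\leq2,\qquad|S_1\cap(m-S_2)|\geq\rho^2L/6.
\]
Then the pairs that are not good form a set of area at most $4\rho^{5/2}L^2$.
\end{lemma}

\begin{proof}
Let $f=\mathbf 1_{S_1+[0,1)}*\mathbf 1_{S_2+[0,1)}$ and $A=|S_1||S_2|$. The function $f$ is continuous, piecewise linear and supported on $[0,2L]$. It satisfies $\widehat f(0)=A$ and $\|\widehat f\|_1\leq A^{1/2}$. Also, $f(x)$ is a convex combination of the numbers $|S_1\cap(m-S_2)|$ with $0\leq x-m\leq2$. Put
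\[
F(u,u')=\frac1{J_0}\sum_{j'=1}^{J_0}\sum_{j\in\Z}u\,f(D-ju-j'u').
\]
The inner sum has at most $3L/u$ non-zero terms. If $F(u,u')\geq A/2$, one of the values of $f$ is therefore at least $A/(6L)\geq\rho^2L/6$, and $(u,u')$ is good.

Let $\Delta(\theta)=J_0^{-1}\sum_{j'=1}^{J_0}\chi(j'\theta)$. By Poisson summation,
\[
|F(u,u')-A|\leq\sum_{k\neq0}|\widehat f(k/u)|\,|\Delta(ku'/u)|.
\]
The function $u'\mapsto\Delta(ku'/u)$ has period $u/|k|\leq L$ and mean square $1/J_0$. So its modulus has integral at most $2LJ_0^{-1/2}$ over $[0,L]$. Moreover, the substitution $\theta=k/u$ gives
\[
\int_0^L\sum_{k\neq0}|\widehat f(k/u)|\,du=\int_\R|\widehat f(\theta)|\,\theta^{-2}\sum_{1\leq k\leq L|\theta|}k\;d\theta\leq L^2A^{1/2}.
\]
Hence $\iint|F-A|\leq2J_0^{-1/2}L^3A^{1/2}$. By Markov's inequality, the set where $F<A/2$ has area at most $4J_0^{-1/2}L^3A^{-1/2}\leq4\rho^{5/2}L^2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

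The hypothesis \eqref{single} becomes weaker as $s$ decreases. Since $C_0$ may be taken large, we can assume that $s$ is smaller than a suitable absolute constant and that $\lambda\geq s^{-15}$. Put $\rho=s^2$ and $J=\lceil\lambda^2\rceil$. Take $d_1,M,t_0$ from Corollary \ref{tuning}, set $d=\max\{d_1^2,J\}$, and take $n_0$ from Proposition \ref{diff}. Then $\lambda^2\leq d\leq n_0\leq\lambda^C$. So it is enough to derive a contradiction from
\begin{equation}\label{counter}
|(\mu_1\ff\cdots\ff\mu_n)^\wedge(\xi)|>|\xi|^{-\tau},\qquad\tau=\frac1{3n_0},\qquad n\geq n_0+2,
\end{equation}
when $\delta^{-\lambda}\leq|\xi|\leq\delta^{-2\lambda}$. Throughout, $\delta$ is small in terms of $s$, $\lambda$ and $n$. Let $L$ be the least integer with $q^L\leq\delta$.

\step{Step 1: Replacing two factors by trees}
Let $\phi(x)=(\mu_2\ff\cdots\ff\mu_n)^\wedge(\xi x)$. By \eqref{counter}, there is a unimodular $\omega$ such that the set
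\[
E=\{x\in[1,2]:\operatorname{Re}(\omega\phi(x))\geq|\xi|^{-\tau}/2\}
\]
has $\mu_1(E)\geq|\xi|^{-\tau}/2$. As $|\xi|^{-\tau}\geq\delta^{1/\lambda}$ and $1/\lambda<s/2$, Lemma \ref{trees} gives an $S_1$-tree $X\subset E$. If $\mu_1$ is replaced by the uniform measure on $X$, the Fourier coefficient still has modulus at least $|\xi|^{-\tau}/2$. In the same way, we then replace $\mu_2$ by the uniform measure on an $S_2$-tree $Y\subset[1,2]$, losing another factor $2$. Both $S_1,S_2\subset\{0,\ldots,L-1\}$ have at least $\rho L$ elements.

Let $x_3,\ldots,x_n$ be independent with laws $\mu_3,\ldots,\mu_n$. By Cauchy--Schwarz, in the notation \eqref{Psi},
\[
\E\,\Psi_\xi(\log x_3+\cdots+\log x_n)\geq|\xi|^{-2\tau}/16.
\]

\step{Step 2: The third tree}
Fix values of the $x_j$ with $j>n_0+2$ for which this inequality persists. For $3\leq j\leq n_0+2$, write $\log x_j=k_j/n_0+t_j$, with $k_j\in\Z$ and $0\leq t_j<1/n_0$. The sum of the $k_j$ takes $O(n_0^2)$ values, and $\Psi_\xi(t+h)=\Psi_{\xi e^h}(t)\geq0$. Hence there is $\xi'$, with $|\xi|\leq R:=|\xi'|\lesssim_n|\xi|$, such that
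\[
\E\,\Psi_{\xi'}(t_3+\cdots+t_{n_0+2})\gtrsim_nR^{-2\tau}.
\]
Rounding each $t_j$ down to $R^{-2}\Z$ changes the left side by $O_n(R^{-1})$. Let $\nu$ be the average of the $n_0$ rounded laws. Then $\nu^{\pp n_0}$ dominates $n_0^{-n_0}$ times their convolution, so
\[
\int\Psi_{\xi'}\,d\nu^{\pp n_0}\geq R^{-3\tau}=R^{-1/n_0}.
\]
Let $T$ be the set given by Proposition \ref{diff} at the frequency $\xi'$. Since $R\leq q^{-3\lambda L}$ and $d\geq\lambda^2$,
\begin{equation}\label{Rd}
R^{1/d}\leq q^{-3L/\lambda}\leq e^{2L/\lambda}.
\end{equation}
Thus $\nu(T)\geq q^{3L/\lambda}$. On the other hand, \eqref{single} gives $\nu(I)\lesssim_nq^{sL}$ for intervals $I$ of length $q^L$. As $3/\lambda<s/2$, Lemma \ref{trees} shows that $T$ contains an $S_3$-tree $\{t_\omega\}$, with $S_3\subset\{0,\ldots,L-1\}$ and $|S_3|\geq\rho L$.

\step{Step 3: Selecting good pairs of levels}
Define $D$ and $\sigma$ by $Rq^D=1/200$ and $q^{-\sigma}=M$. Then $\lambda L/2\leq D\leq3\lambda L$, and $\sigma\geq0$ does not depend on $\delta$. Let $a_1<\cdots<a_N$ be the elements of $S_3$ that are at least $\rho L/2$, so that $N\geq\rho L/3$. The intervals $I_i=(a_i-\sigma-1,a_i-\sigma]$ are disjoint and contained in $[\rho L/4,L]$.

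Since $4\rho^{5/2}L^2\leq N^2/2$, Lemma \ref{matching} shows that at least half of the unit squares $I_i\times I_{i'}$ contain a good pair. Among the corresponding $(i,i')$, choose a set $\Gamma$ with $|\Gamma|\geq N/4$ on which $i'-i$ is constant. The two coordinates then order $\Gamma$ in the same way.

Given $\varepsilon\in\{0,1\}^\Gamma$, define $\omega,\omega'\in\{0,1\}^{S_3}$ by $\omega_{a_i}=\omega'_{a_{i'}}=\varepsilon_{(i,i')}$ for $(i,i')\in\Gamma$, with all other coordinates $0$. Let $\mathbf T\subset T\times T$ consist of the resulting points $(t_\omega,t_{\omega'})$. By \eqref{Rd},
\[
|\mathbf T|=2^{|\Gamma|}\geq2^{\rho L/12}\geq R^{1/d}.
\]
Take $\bt\neq\bt'$ and $\theta$ from Proposition \ref{diff}. Let $(i,i')$ be the first element of $\Gamma$ at which the labels of $\bt$ and $\bt'$ differ. Then
\[
q^{a_i}/3\leq|t_1-t_1'|\leq q^{a_i},\qquad q^{a_{i'}}/3\leq|t_2-t_2'|\leq q^{a_{i'}}.
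\]
Both differences are at most $q^{\rho L/2}\leq t_0$.

\step{Step 4: The contradiction}
Pick a good pair $(u,u')\in I_i\times I_{i'}$, with associated integers $j,j',m$. By the definition of the intervals, the ratios $q^u/|t_1-t_1'|$ and $q^{u'}/|t_2-t_2'|$ lie in $[M,5M]$. We have $1\leq j'\leq J_0=\lceil s^{-14}\rceil\leq J$. Also $0\leq m\leq2L-2$, so
\[
0<D-(J_0+2)L\leq ju\leq D.
\]
Hence $1\leq j\leq12\lambda/\rho\leq J$.

Apply Corollary \ref{tuning} once in each variable, with $r=q^u$ and $r=q^{u'}$, and multiply the two polynomials. This gives a $d$-admissible $P$ with
\[
\tfrac14q^{ju+j'u'}\leq|P(e^{t_1-t_1'},e^{t_2-t_2'})|\leq9q^{ju+j'u'}.
\]
Put $\zeta=\xi'\theta P(e^{t_1-t_1'},e^{t_2-t_2'})$. Since $D-2\leq ju+j'u'+m\leq D$ and $Rq^D=1/200$,
\[
\frac1{800}\leq|\zeta|q^m\leq\frac{27q^{-2}}{200}<\frac12.
\]
Now \eqref{Rd}, Proposition \ref{diff} and Proposition \ref{bilinear} give
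\[
e^{-2L/\lambda}\leq R^{-1/d}\leq\Bil(\zeta;X,Y)\leq\exp(-cs^4L/6).
\]
This is false, because $\lambda\geq s^{-15}$ and $s$ is small. So \eqref{counter} cannot hold, and Theorem \ref{main} follows. \qed

\end{document}
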